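\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage{amssymb}
\usepackage[british]{babel}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newenvironment{remark}{\begin{rem}}{\hfill$\lozenge$\end{rem}}

\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\diag{diag}
\newcommand{\eps}{\varepsilon}
\newcommand{\rmo}{\mathrm{o}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bff}{\mathbf f}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}

\begin{document}

\title[Local limit theorems on graphs and groups of polynomial growth]{Local limit
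theorems for diffusive and superdiffusive processes on graphs and groups of
polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Gnedenko's local limit theorem for finitely generated torsion-free
nilpotent groups: if an aperiodic random walk has a non-degenerate scaling limit
in law, then its rescaled transition probabilities converge uniformly. No symmetry,
moment condition or pointwise bound on the jump rates is needed. The underlying
regularity estimate holds on all vertex-transitive graphs of polynomial growth.
On nilpotent Lie groups we prove Stone's theorem for scalings that preserve the lower
central series, and we show that it can fail for other scalings. In particular,
a finite second moment suffices for all aperiodic walks in the discrete case and for
all centred aperiodic walks in the continuous case.
\end{abstract}

\maketitle

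\section{Introduction}

\noindent
Particles, excitations and information often travel through a network by hops that
pass over many edges at once. When long hops are rare, the distance covered on a
lattice in time $t$ is of order $t^{1/2}$. When they are frequent enough, the spread
is faster, and the process is called superdiffusive \cite{MK}. In either regime one
wants to know the probability of being at a given vertex, because return
probabilities and the width at half maximum are read off from it. Convergence in law
does not give this information, since it sees only regions of macroscopic size.
What is needed is a local limit theorem.

Estrada, Hameed, Hatano and Langer \cite{PartI} modelled long hops by operators
$\sum_k c_kL_k$, where the path Laplacian $L_k$ describes hops of length $k$, and
they studied the infinite path. Estrada, Hameed, Langer and Puchalska
\cite[Theorem~4.7]{PartII} treated the Mellin transform, $c_k=k^{-s}$, on the square
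lattice. For $s>2$, $s\ne4$, and $\alpha=\min\{s-2,2\}$ they showed that the solution
of the diffusion equation with a point source satisfies
\begin{equation}\label{square}
  u_x(t)=t^{-\frac2\alpha}F_s\bigl(t^{-\frac1\alpha}x\bigr)+\rmo\bigl(t^{-\frac2\alpha}\bigr)
  \qquad\text{uniformly in } x\in\ZZ^2 .
\end{equation}
Both papers rely on the Fourier transform. The Mellin transform, however, makes sense
on every graph of polynomial growth. By the theorems of Gromov \cite{Gromov} and
Trofimov \cite{Trofimov}, the vertex-transitive graphs of this kind are
quasi-isometric to Cayley graphs of finitely generated torsion-free nilpotent groups.
We call these groups \emph{nilpotent lattices}.

In the commutative case the general answer is classical. Gnedenko's theorem \cite{GK}
and its multidimensional versions \cite{Rvaceva,Griffin} say that an aperiodic walk
on $\ZZ^d$ satisfies a formula like \eqref{square} as soon as it has a non-degenerate
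scaling limit in law. Stone \cite{Stone} proved the analogue on $\RR^d$.

For nilpotent groups, local theorems have been established one class of walks at a
time. Alexopoulos \cite{Alex} treated centred, finitely supported walks on groups of
polynomial growth. Breuillard \cite{Breuillard} and Diaconis and Hough \cite{DH}
treated the real Heisenberg group, and Hough \cite{Hough} centred walks on nilpotent
Lie groups under moment and regularity conditions. B\'enard and Breuillard
\cite{BBlocal} removed the regularity conditions and allowed a drift. They require
moments of high order, namely $2(\dim G)^2$ in the centred case. In the
superdiffusive regime Chen, Kumagai, Saloff-Coste, Wang and Zheng \cite{CKSWZbook}
proved local theorems for symmetric walks on nilpotent lattices. These rest on heat
kernel estimates that are available for finite mixtures of explicit stable-like
kernels \cite{CKSWZ}; see \cite{SZ} for recent work on such walks.

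Our aim is to prove the theorems of Gnedenko and Stone themselves. The main result is
Theorem~\ref{th:gnedenko}. It states that, for an arbitrary aperiodic walk on a
nilpotent lattice, convergence in law to a non-degenerate limit is \emph{equivalent}
to the uniform local limit theorem. The jumps may be directed, heavy-tailed and
supported on a sparse set, the walk may have a drift, and the rescaling may be
anisotropic. That the limit has a continuous density is part of the conclusion.
Theorem~\ref{th:stone} is the corresponding result on nilpotent Lie groups. It needs
one condition on the rescaling, which cannot be omitted, and it lowers the moment
assumption of \cite{BBlocal} for centred walks to the optimal order $2$. It does not
cover all the walks with drift that are treated in \cite{BBlocal}, and neither
theorem gives a rate of convergence.

The proofs use no Fourier analysis. We measure the size of a group element by how far
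it moves the heat kernel in $\ell^2$. This length is at most of order $\sqrt m$ at a
typical difference of two independent walks of $m$ steps. Convergence in law makes
such differences approximately dense at every scale, and successive approximation then
bounds the length of \emph{every} element. Distances defined by the heat kernel occur
in \cite{CL,LP}, and the passage from translation estimates to pointwise bounds
follows Hebisch and Saloff-Coste \cite{HSC}. The use of commutators to gain regularity
along the central series is an idea from \cite{Breuillard,DH,Hough,BBlocal}. The new
step is that the translation estimates are deduced from convergence in law alone.

The paper is arranged as follows. Section~\ref{sec:prelim} fixes the setting and
recalls criteria for convergence in law. In Section~\ref{sec:time} we estimate the
time evolution on a vertex-transitive graph (Theorem~\ref{th:graph}).
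Section~\ref{sec:lattice} contains the main result and its consequences for path
Laplacians. Lie groups are treated in Section~\ref{sec:lie}, which ends with a
counterexample (Remark~\ref{re:counter}).

\section{Preliminaries}
\label{sec:prelim}

\noindent
Let $\Gamma=(V,E)$ be an infinite, connected, locally finite, vertex-transitive graph
with distance $d$, balls $B(x,r)$ and base vertex $o$. Let $\delta_k$ be the number of
vertices at distance $k$ from $o$. If $c_k\ge0$ and $\sum_kc_k\delta_k<\infty$, then
\begin{equation}\label{defL}
  L=\sum_{k=1}^\infty c_kL_k,\qquad (L_kf)(x)=\sum_{y:\,d(x,y)=k}\bigl(f(x)-f(y)\bigr),
\end{equation}
is a bounded operator in $\ell^2(V)$. The solution of $u'=-Lu$ with a unit mass at $o$
as initial value is $u_x(t)=e^{-tL}(x,o)$. The matrix $e^{-L}$ is stochastic and
invariant under automorphisms, and these are the only properties that we use.

So let $H$ be a transitive group of automorphisms of $\Gamma$, and let $P$ be any
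stochastic matrix with $P(hx,hy)=P(x,y)$ for $h\in H$. We write $p_n(x,y)$ for the
entries of $P^n$. Choose $g_x\in H$ with $g_xo=x$, and let $\mu$ give the mass
$P(o,x)$ to $g_x$. Whenever $\mu$ is a probability measure on a group, we set
\[
  S_n=\xi_1\xi_2\cdots\xi_n
\]
with independent steps $\xi_j$ of law $\mu$. A prime denotes an independent copy. In
the present situation $X_n=S_no$ is the Markov chain with matrix $P$ started at $o$.

We always assume that $\Gamma$ has polynomial growth. Then $|B(o,r)|\asymp r^Q$ for
$r\ge1$ with some integer $Q$; see \cite[Theorem~5.11]{Woess}. Moreover, every
$H$-invariant function $f:V\times V\to[0,\infty)$ satisfies
\begin{equation}\label{mtp}
  \sum_y f(o,y)=\sum_x f(x,o).
\end{equation}
Indeed, if $f$ vanishes at distances larger than $R$, then summation over a ball gives
$|B(o,r)|\sum_yf(o,y)\le|B(o,r+R)|\sum_xf(x,o)$, and
$\liminf_r|B(o,r+R)|/|B(o,r)|=1$. Symmetry and monotone convergence give \eqref{mtp}.

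Next let $\fg$ be a real nilpotent Lie algebra of dimension $D$ with a Euclidean norm.
We identify the simply connected group $G$ with $\fg$, equipped with the
Baker--Campbell--Hausdorff product. The following facts can be found in \cite{CG}.
The identity is $0$, the inverse of $x$ is $-x$, and Lebesgue measure is bi-invariant.
The map $\Ad(a)x=axa^{-1}$ is linear and unipotent. The subspaces $\fg_1=\fg$,
$\fg_{i+1}=[\fg,\fg_i]$ also form the lower central series of the group $G$. Every
nilpotent lattice is a discrete cocompact subgroup $\Lambda$ of such a group. When a
lattice is given, we normalize Lebesgue measure so that its covolume is $1$.

A probability measure on a topological group is called \emph{aperiodic} if it is not
concentrated on a coset of a proper closed subgroup. Equivalently, the support of
$\xi_1^{-1}\xi_1'$ generates a dense subgroup. Every probability measure on $G$ with a
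density is aperiodic. The following criterion is well known.

\begin{lemma}\label{le:aper}
Let $H$ be a discrete nilpotent group or a simply connected nilpotent Lie group.
A probability measure on $H$ is aperiodic if its image in $H/[H,H]$ is.
\end{lemma}

\begin{proof}
We show that a closed subgroup $M$ with dense image in $H/[H,H]$ equals $H$. This is
clear if $H$ is commutative. Otherwise let $H_\kappa$ be the last non-trivial term of
the lower central series. A commutator of length $\kappa$ depends only on the classes
of its entries modulo $[H,H]$, and it does so continuously. Hence $M\supseteq H_\kappa$,
and we conclude by induction, applied to $H/H_\kappa$.
\end{proof}

A \emph{scaling} is a sequence of invertible linear maps $A_n$ of $\fg$ such that
$A_n\to0$ and such that the limit
\[
  [x,y]_\infty=\lim_{n\to\infty}A_n\bigl[A_n^{-1}x,A_n^{-1}y\bigr]
\]
exists for all $x,y\in\fg$. The products $x\cdot_ny=A_n\bigl((A_n^{-1}x)(A_n^{-1}y)\bigr)$
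are then polynomials of bounded degree. They converge coefficientwise to the product
$\cdot_\infty$ of a nilpotent group $G_\infty$. Given also elements $a_n\in G$, we set
\[
  v_n=|\det A_n|^{-1},\qquad z_n(x)=A_n(a_n^{-1}x).
\]
Convergence in law to a non-degenerate limit means the following:
\begin{equation}\label{W}\tag{W}
  Z_n=z_n(S_n)\ \text{converges in law to an aperiodic measure $\nu$ on $G_\infty$.}
\end{equation}

Automorphisms that tend to $0$ form a scaling. For another example, take a filtration
$\fg=\fg^{(1)}\supseteq\fg^{(2)}\supseteq\cdots$ that ends in $\{0\}$ and satisfies
$[\fg^{(i)},\fg^{(j)}]\subseteq\fg^{(i+j)}$. Write $\fg^{(i)}=\fm_i\oplus\fg^{(i+1)}$, and
let the dilation $\Delta_r$ be multiplication by $r^i$ on $\fm_i$. Then
$(\Delta_{r_n})$ is a scaling whenever $r_n\searrow0$.

Let $\Phi\ni0$ be a bounded fundamental domain of a lattice $\Lambda$. The sets
$z_n(x\Phi)=z_n(x)\cdot_nA_n\Phi$, $x\in\Lambda$, tile $\fg$ and have measure $1/v_n$.
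The diameters of those tiles that meet a given bounded set tend to $0$ uniformly.
Hence every point of $\fg$ is a limit of points $z_n(x_n)$ with $x_n\in\Lambda$, and
\begin{equation}\label{riemann}
  \frac1{v_n}\sum_{x\in\Lambda}\psi\bigl(z_n(x)\bigr)\to\int_\fg\psi,
  \qquad \psi\in C_c(\fg).
\end{equation}
This is true for every choice of the $a_n$, in particular for $a_n=0$.

We finish with two criteria for \eqref{W}, which are needed only in the applications.
Moments refer to the word length with respect to a compact generating set.

\begin{theorem}\label{th:clt}{\rm \cite{BBcentral}}
Let $\mu$ be a probability measure on $G$ with a finite second moment whose image in
$\fg/\fg_2$ is not concentrated on an affine hyperplane. Let $\fm_1$ be a complement
of $\fg_2$, and let $\bar x\in\fm_1$ represent the mean of this image. Then
\[
  \fg^{(0)}=\fg^{(1)}=\fg,\qquad \fg^{(i+1)}=[\fg,\fg^{(i)}]+[\bar x,\fg^{(i-1)}]
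\]
defines a filtration, and \eqref{W} holds with $A_n=\Delta_{n^{-1/2}}$, $a_n=n\bar x$
and a measure $\nu$ that has a smooth density.
\end{theorem}

In \cite{BBcentral} the centring is on the right. The version above is obtained by
applying that result to the inverse steps. The second criterion is a standard
consequence of the convergence of generators; cf.\ \cite{CKSWZbook} for symmetric walks.

\begin{proposition}\label{pr:sums}
Let $(A_n)$ be a scaling. Suppose that the ordinary sums $A_n(\xi_1+\dots+\xi_n)$
converge in law to a measure whose image in $\fg/[\fg,\fg]_\infty$ is aperiodic.
Then \eqref{W} holds with $a_n=0$.
\end{proposition}

\begin{proof}
Set $\mathcal B_nh=n\,\EE[h(A_n\xi_1)-h(0)]$ for $h\in C_c^\infty(\fg)$. By the theory of
triangular arrays \cite[Chapter~15]{Kallenberg} we have $\mathcal B_nh\to\mathcal Bh$,
where $\mathcal B$ is the L\'evy--Khinchin functional of the limit. Moreover,
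$|\mathcal B_nh|\le C\|h\|_{C^2}$, and $\sup_nn\,\PP(|A_n\xi_1|>R)\to0$ as $R\to\infty$.

For $f\in C_c^\infty(\fg)$ put $h_{n,z}(y)=f(z\cdot_ny)$. For bounded $z$ these
functions converge in $C^2$ to $h_{\infty,z}$, uniformly in $z$. As $z\to\infty$, their
supports leave every bounded set, uniformly in $n$. Hence
$\mathcal B_nh_{n,z}\to\mathcal Bh_{\infty,z}$ uniformly in $z\in\fg$. By Hunt's theorem
the limit is the generator, applied to $f$, of a convolution semigroup $(\nu_t)$ on
$G_\infty$, and $C_c^\infty$ is a core for it \cite[Section~5.3]{Applebaum}. The
approximation theorem \cite[Theorem~1.6.5]{EK} shows that $A_nS_n$ converges in law
to $\nu_1$.

The quotient map onto $\fg/[\fg,\fg]_\infty$ is a homomorphism both for $+$ and for
$\cdot_\infty$. So the images of $\nu_1$ and of the limit of the sums have the same
L\'evy--Khinchin functional and coincide. Now Lemma~\ref{le:aper} applies.
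\end{proof}

\section{Time evolution on a vertex-transitive graph}
\label{sec:time}

\noindent
Let $H$ be a discrete group or a Lie group with a probability measure $\mu$.
A \emph{length function} is a continuous function $\rho:H\to[0,\infty)$ that vanishes
at the identity and satisfies $\rho(g^{-1})=\rho(g)$ and $\rho(gh)\le\rho(g)+\rho(h)$.
We call it \emph{admissible} if
\begin{equation}\label{adm}
  \EE\,\rho\bigl(S_m^{-1}S_m'\bigr)^2\le2m\qquad\text{for all } m\ge1.
\end{equation}
The first lemma produces such functions from the time evolution.

\begin{lemma}\label{le:length}
Let $\pi$ be a strongly continuous orthogonal representation of $H$ in a real Hilbert
space, let $f$ be a vector, and set $f_k=\EE\,\pi(S_k)f$. Then $\|f_k\|$ is
non-increasing. For every $n\ge1$ with $f_n\ne0$,
\[
  \rho(g)=\frac1{\|f_n\|}\Biggl(\sum_{k=n}^{2n-1}\|\pi(g)f_k-f_k\|^2\Biggr)^{1/2}
\]
is an admissible length function.
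\end{lemma}

\begin{proof}
The number $\rho(g)$ is the displacement of a fixed vector in a direct sum of copies
of $\pi$, so $\rho$ is a length function. Since $f_{k+m}=\EE\,\pi(S_m)f_k$, we have
\[
  \EE\bigl\|\pi(S_m^{-1}S_m')f_k-f_k\bigr\|^2=\EE\bigl\|\pi(S_m')f_k-\pi(S_m)f_k\bigr\|^2
  =2\|f_k\|^2-2\|f_{k+m}\|^2 .
\]
This gives the monotonicity. The sum of the right-hand sides over $n\le k<2n$
telescopes and is at most $2m\|f_n\|^2$.
\end{proof}

We also need an elementary recursion.

\begin{lemma}\label{le:rec}
Let $w_n>0$ satisfy $w_n\le Kw_m$ whenever $n\le2m$, and let $q_n\ge0$ be
non-increasing. Suppose that for every $\eps>0$ there is $C_\eps$ such that
$q_{2n}\le\eps q_n+C_\eps/w_n$ for all large $n$. Then $w_nq_n$ is bounded.
The hypothesis holds, in particular, if
\begin{equation}\label{rec}
  q_{2n}\le C\sqrt{m/n}\;q_n+C/w_m\qquad\text{for all } m,n\ge1.
\end{equation}
\end{lemma}

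\begin{proof}
With $\eps=1/(2K)$ we get $w_{2n}q_{2n}\le\frac12w_nq_n+KC_\eps$. Hence $w_nq_n$ is
bounded along the powers of two, and then for all $n$ by monotonicity. For the last
statement take $m=\lceil2^{-i}n\rceil$ with a large fixed $i$, and note that
$w_n\le K^iw_m$.
\end{proof}

For the rest of this section $\Gamma$, $H$, $P$ and $\mu$ are as at the beginning of
Section~\ref{sec:prelim}, and $H$ carries the discrete topology.

\begin{proposition}\label{pr:bounds}
Let $B_m\subseteq V$, $m\ge1$, be finite and non-empty with $|B_n|\le K|B_m|$ for
$n\le2m$. Suppose that every admissible length function that vanishes on the
stabilizer of $o$ satisfies $\rho(g)\le K\sqrt m$ whenever $go\in B_m$. Then there is
$C$ such that
\[
  p_n(o,y)\le\frac C{|B_n|},\qquad
  |p_n(x,y)-p_n(o,y)|\le\frac C{|B_n|}\sqrt{\frac mn}
\]
for all $m,n\ge1$, $x\in B_m$ and $y\in V$.
\end{proposition}

\begin{proof}
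By \eqref{mtp} the matrices $P^n$ are doubly stochastic, and all rows and columns of
$P^n$ have the same $\ell^2$-norm $q_n$. Apply Lemma~\ref{le:length} to the action of
$H$ on $\ell^2(V)$ and to the unit mass at $o$. Then $\pi(g)f_k=p_k(go,\cdot)$, so
$\rho$ vanishes on the stabilizer. Multiplication by $P$ from the right is a
contraction of $\ell^2(V)$. Hence $\|p_k(x,\cdot)-p_k(o,\cdot)\|_2$ is non-increasing
in $k$, and the hypothesis gives
\begin{equation}\label{l2diff}
  \|p_{2n}(x,\cdot)-p_{2n}(o,\cdot)\|_2\le K\sqrt{m/n}\;q_n,\qquad x\in B_m .
\end{equation}
The mean of $p_{2n}(x,\cdot)$ over $x\in B_m$ is a probability vector with entries at
most $1/|B_m|$, so its norm is at most $|B_m|^{-1/2}$. Thus \eqref{rec} holds with
$w_m=|B_m|^{1/2}$, and $q_n^2\le C/|B_n|$ by Lemma~\ref{le:rec}.

For $N\ge3$ and $n=\lfloor N/3\rfloor$ write $P^N=P^{2n}P^{N-2n}$. The Cauchy--Schwarz
inequality and \eqref{l2diff} yield $p_N(o,y)\le q_n^2$ and
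$|p_N(x,y)-p_N(o,y)|\le K\sqrt{m/n}\,q_n^2$. This proves the claim because
$N\le5n$ and $|B_N|\le K^3|B_n|$. The cases $N=1,2$ are covered by enlarging $C$.
\end{proof}

In the next theorem the only information about large scales is that the walk reaches
balls of macroscopic size.

\begin{theorem}\label{th:graph}
Let $1\le b_1\le b_2\le\cdots$ satisfy $b_{2n}\le Kb_n$ with some $K\ge2$. Assume that
\begin{itemize}
\item[(i)] for every neighbour $x$ of $o$ there are $w\in V$ and $m\ge1$ such that
$p_m(w,o)>0$ and $p_m(w,x)>0$;
\item[(ii)] for every $\eps>0$ there is $\eta>0$ such that, for all large $n$, we have
$\PP\bigl(d(X_n,x)\le\eps b_n\bigr)\ge\eta$ for all $x$ in some ball of radius $b_n$.
\end{itemize}
Then there are $C,\theta>0$ such that, for all $n\ge1$ and $x,x',y\in V$,
\[
  p_n(x,y)\le Cb_n^{-Q},\qquad
  |p_n(x,y)-p_n(x',y)|\le Cb_n^{-Q}\biggl(\frac{d(x,x')}{b_n}\biggr)^\theta .
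\]
\end{theorem}

\begin{proof}
Let $\rho$ be admissible and vanish on the stabilizer. Then $\rho(go,ho)=\rho(g^{-1}h)$
defines an invariant pseudometric on $V$ with $\EE\,\rho(X_m,X_m')^2\le2m$. Let
$\omega(r)$ be its maximum over pairs at distance at most $r$. All constants below are
independent of $\rho$. By (i) we have $\omega(1)\le C$, and hence $\omega(r)\le Cr$.

We use (ii) with $\eps=K^{-4}$ and large $n=16m$, so that $\eps b_n\le b_m$. Let
$d(x,y)\le b_n$. By invariance we may assume that $x$ is the centre of the ball in
(ii). With probability at least $\eta^2$ we have $d(X_n,x)\le b_m$ and
$d(X_n',y)\le b_m$. For one such outcome also $\rho(X_n,X_n')^2\le2n/\eta^2$. Therefore
\[
  \omega(b_{16m})\le2\omega(b_m)+\eta^{-1}\sqrt{32m}.
\]
It follows that $4^{-j}\omega(b_{16^j})$ is bounded, and so $\omega(b_m)\le C\sqrt m$ for
all $m$. Proposition~\ref{pr:bounds} applies with $B_m=B(o,b_m)$ and gives the first
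estimate.

For the second one we may assume that $1\le d(x,x')\le b_n$. Let $m$ be minimal with
$b_m\ge d(x,x')$. Then $b_m\le Cd(x,x')$ and $b_n/b_m\le K(n/m)^{\log_2K}$. The claim
follows from Proposition~\ref{pr:bounds} with $\theta=1/(2\log_2K)$.
\end{proof}

\begin{remark}
For $P=e^{-L}$ condition (i) holds if $c_1>0$. The theorem then shows that $u_x(n)$
differs from its mean over $B(x,\eps b_n)$ by at most $C\eps^\theta b_n^{-Q}$.
Asymptotic formulae for the masses of macroscopic balls therefore turn into pointwise
ones, whatever the coefficients $c_k$ are.
\end{remark}

\section{Diffusion and superdiffusion on a nilpotent lattice}
\label{sec:lattice}

\noindent
This section leads to Theorem~\ref{th:gnedenko}. The three preparatory lemmas are also
needed for Lie groups. For them, $H$ is either a lattice $\Lambda$ in $G$ with counting
measure or $G$ itself with Lebesgue measure, $\mu$ is aperiodic on $H$, and \eqref{W}
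holds. A limit `as $A_ng\to0$' is taken as $n\to\infty$ and $A_ng\to0$ simultaneously,
with $g\in H$.

Let $\tau$ be independent of everything else with $\PP(\tau=j)=2^{-j}$, $j\ge1$, and let
$Y_m$ be the product of $\tau$ independent copies of $S_m^{-1}S_m'$. The support of such
a product of symmetric variables is the closed subgroup generated by the support of
one factor. Since $A_m(S_m^{-1}S_m')=(-Z_m)\cdot_mZ_m'$, the following statements hold
with $M=H$ and $\fh=\fg$:
\begin{itemize}
\item[(Y1)] $Y_m$ takes values in $M$, and the support of $Y_1$ is $M$;
\item[(Y2)] $A_mY_m$ converges in law to a measure with support $\fh$;
\item[(Y3)] $\EE\,\rho(Y_m)\le C\sqrt m$ for all $m$ and all admissible $\rho$.
\end{itemize}
By (Y2) and compactness, for every $\eps>0$ there are $\eta>0$ and $m_0\ge2$ such that
\begin{equation}\label{dense}
  \PP\bigl(|A_mY_m-z|<\eps\bigr)\ge\eta,\qquad m\ge m_0,\; z\in\fh,\; |z|\le1.
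\end{equation}

We first show that \eqref{W} forces the scaling and the centring to be regular. This is
a non-commutative form of the convergence of types.

\begin{lemma}\label{le:types}
There is $K$ such that $\|A_mA_n^{-1}\|\le K$ whenever $n\le2m$, and
$\|A_n\Ad(a_n)^{\pm1}A_n^{-1}\|\le K$ for all $n$.
\end{lemma}

\begin{proof}
Consider a family of random variables $U$ in $G$, each of which comes with an index
$n$. We call it \emph{tight at scale $n$} if the variables $A_nU$ form a tight family.
This property passes to inverses and to products with a bounded number of factors,
independent or not. Take $m_0$ from \eqref{dense} with $\eps=\frac12$. For families
with $m\ge m_0$ we make two claims.
\begin{itemize}
\item[(A)] If $T$ ranges over automorphisms of $G$ and $T(S_m^{-1}S_m')$ is tight at
scale $n$, then $A_nTA_m^{-1}$ is bounded.
\item[(B)] If $m+k\le n$, $a\in G$ and $a^{-1}S_k$ is tight at scale $n$, then
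$A_n\Ad(a^{-1})A_m^{-1}$ is bounded.
\end{itemize}
In (A) the family $T(Y_m)$ is also tight at scale $n$. Let $R=A_nTA_m^{-1}$, and apply
\eqref{dense} to a unit vector $z$ with $|Rz|=\|R\|$. We get $|A_nT(Y_m)|\ge\frac12\|R\|$
with probability at least $\eta$, which proves (A).

For (B) write $S_n=U_1U_2U_3$ with blocks of $n-m-k$, $m$ and $k$ steps, and set
$\tilde S_n=U_1U_2'U_3$. By \eqref{W},
\[
  U_3^{-1}U_2^{-1}U_2'U_3=(a_n^{-1}S_n)^{-1}(a_n^{-1}\tilde S_n)
\]
is tight at scale $n$. Conjugation by $a^{-1}U_3$ shows that the same is true of
$\Ad(a^{-1})(U_2^{-1}U_2')$, and (A) applies.

The case $k=0$, $a=0$ of (B) gives
\begin{equation}\label{mono}
  \|A_nA_m^{-1}\|\le C,\qquad m\le n;
\end{equation}
the values $m<m_0$ are included because $(A_n)$ is bounded. Now let $n$ be large,
$m=\lfloor n/D\rfloor$ and $T=\Ad(a_m^{-1})$. With copies $W_1,W_2,\ldots$ of
$a_m^{-1}S_m$ we have
\[
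  a_m^{-j}S_{jm}=T^{j-1}(W_1)\,T^{j-2}(W_2)\cdots W_j .
\]
So if $A_nT^iA_m^{-1}$ is bounded for $0\le i<j$, then $a_m^{-j}S_{jm}$ is tight at
scale $n$. If in addition $j<D$, then (B) shows that $A_nT^jA_m^{-1}$ is bounded. By
induction we get boundedness for $0\le j<D$. Since $(T-I)^D=0$, every power $T^j$ is a
linear combination of $I,\ldots,T^{D-1}$ with coefficients that depend only on $j$
and $D$. Hence boundedness holds for every fixed $j$.

In particular, with $N=4Dm$ the family $S_N^{-1}S_N'$ is tight at scale $n$, and
$A_nA_N^{-1}$ is bounded by (A). As $N\ge2n$, this and \eqref{mono} prove the first
assertion. Finally, $A_{2n}\Ad(a_n^{-1})A_n^{-1}$ is bounded by \eqref{mono} and (B).
Hence $A_n\Ad(a_n^{-1})A_n^{-1}$ is bounded, and so is its inverse, because the
determinant is $1$.
\end{proof}

Set $\Omega_m=\{x\in\fg:|A_mx|\le1\}$. The lemma shows that $v_n\le K^Dv_m$ for
$n\le2m$. Since $\|A_mA_n^{-1}\|\le K^j$ for $m=\lceil2^{-j}n\rceil$, a diagonal argument
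gives
\begin{equation}\label{small}
  A_ng_n\to0\quad\Longrightarrow\quad g_n\in\Omega_{m_n}\ \text{for some } m_n=\rmo(n).
\end{equation}
Writing $x=a_n(a_n^{-1}x)$ we also obtain
\begin{equation}\label{Adbound}
  \|A_n\Ad(x)A_n^{-1}\|\le C_R\qquad\text{if } |z_n(x)|\le R.
\end{equation}
The set $\{|z_n|\le R\}$ has measure at most $C_Rv_n$ in $H$. So any two probability
densities $u$ and $\tilde u$ on $H$ satisfy
\begin{equation}\label{scheffe}
  \|u-\tilde u\|_1=2\int(u-\tilde u)_+
  \le2C_Rv_n\sup_{|z_n|\le R}|u-\tilde u|+2\int_{|z_n|>R}u .
\end{equation}

The following lemma is the central step. It turns the averaged bound \eqref{adm} into
a bound for individual elements.

\begin{lemma}\label{le:chain}
Let $\fh$ be a subspace that is invariant under all $A_n$, and let $M\subseteq\fh$ be a
closed subgroup of $H$. Suppose that there are random variables $Y_m$ that satisfy
{\rm(Y1)--(Y3)}. Then for every $\eps>0$ there is $C_\eps$ with the following property:
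for every admissible $\rho$, every $m$ and every $g\in M\cap\Omega_m$ there is $h\in M$
with
\[
  \rho(h)\le C_\eps\sqrt m\qquad\text{and}\qquad |h^{-1}g|<\eps .
\]
\end{lemma}

\begin{proof}
Choose $\eps_0>0$ such that $|(-y)\cdot_mz|\le1/K$ for all $m$ whenever $|z|\le1$ and
$|y-z|<\eps_0$. Take $\eta$ and $m_0$ from \eqref{dense} for $\eps_0$. Let $m\ge m_0$
and $g\in M\cap\Omega_m$. With probability at least $\eta$ we have
$|A_m(Y_m^{-1}g)|\le1/K$, and then $Y_m^{-1}g\in\Omega_{\lceil m/2\rceil}$ by
Lemma~\ref{le:types}. By (Y3) and Markov's inequality there is therefore $h_1\in M$ with
\[
  \rho(h_1)\le2C\eta^{-1}\sqrt m,\qquad h_1^{-1}g\in M\cap\Omega_{\lceil m/2\rceil}.
\]
We repeat this step with $h_1^{-1}g$, and continue until the index is smaller than
$m_0$. Since $\lceil m/2\rceil\le2m/3$ for $m\ge2$, the lengths of the elements
$h_1,h_2,\ldots$ add up to at most $C'\sqrt m$.

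The remainder $g'$ lies in the compact set $M\cap\bigcup_{m<m_0}\Omega_m$. The function
$g'\mapsto\PP(|Y_1^{-1}g'|<\eps)$ is lower semicontinuous and, by (Y1), positive on this
set. Hence it is bounded below there, and one last step with $Y_1$ finishes the proof.
\end{proof}

The last lemma identifies the limit once equicontinuity is known. As usual, $C_0(\fg)$
consists of the continuous functions that vanish at infinity.

\begin{lemma}\label{le:ident}
Let $f_n$ be probability densities on $H$ whose images $\nu_n$ under $z_n$ converge
weakly to $\nu$. Suppose that
\begin{equation}\label{equi}
  v_n\sup_{x\in H}|f_n(xg)-f_n(x)|\to0\qquad\text{as } A_ng\to0.
\end{equation}
Then $\nu$ has a density $F\in C_0(\fg)$, and $v_nf_n(x)-F(z_n(x))\to0$ uniformly in
$x\in H$.
\end{lemma}

\begin{proof}
Let $\psi_\delta$ be a continuous probability density on $\fg$ supported in
$\{|z|\le\delta\}$, and set
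\[
  F_{\delta,n}(z)=\int\psi_\delta\bigl((-z)\cdot_ny\bigr)\nu_n(\rd y),\qquad
  F_\delta(z)=\int\psi_\delta\bigl((-z)\cdot_\infty y\bigr)\nu(\rd y).
\]
Weak convergence and equicontinuity give $F_{\delta,n}\to F_\delta$ locally uniformly.
By tightness these functions tend to $0$ as $z\to\infty$, uniformly in $n$. So the
convergence is uniform, and $F_\delta\in C_0(\fg)$. On the other hand,
\[
  F_{\delta,n}(z_n(x))=\int_H\psi_\delta(A_ng)f_n(xg)\,\rd g,\qquad
  \frac1{v_n}\int_H\psi_\delta(A_ng)\,\rd g\to1;
\]
see \eqref{riemann}. Hence \eqref{equi} implies that
\[
  \eps(\delta)=\limsup_{n\to\infty}\,\sup_{x\in H}\bigl|v_nf_n(x)-F_\delta(z_n(x))\bigr|
\]
tends to $0$ with $\delta$. Every point of $\fg$ is a limit of points $z_n(x_n)$, so
$\|F_\delta-F_{\delta'}\|_\infty\le\eps(\delta)+\eps(\delta')$. Thus $F_\delta$ converges
uniformly to some $F\in C_0(\fg)$. Since $F_\delta(z)\,\rd z\to\nu$ weakly as
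$\delta\to0$, the function $F$ is the density of $\nu$.
\end{proof}

We can now prove Gnedenko's theorem for nilpotent lattices.

\begin{theorem}\label{th:gnedenko}
Let $\Lambda$ be a lattice in a simply connected nilpotent Lie group $G$, and let $\mu$
be an aperiodic probability measure on $\Lambda$. Let $(A_n)$ be a scaling and
$a_n\in G$. Then the following statements are equivalent:
\begin{itemize}
\item[(a)] $A_n(a_n^{-1}S_n)$ converges in law to an aperiodic measure $\nu$ on $G_\infty$;
\item[(b)] there is a probability density $F\in C_0(\fg)$ such that
\begin{equation}\label{llt}
  \PP(S_n=x)=|\det A_n|\,\Bigl(F\bigl(A_n(a_n^{-1}x)\bigr)+\rmo(1)\Bigr),
  \qquad n\to\infty,
\end{equation}
uniformly in $x\in\Lambda$.
\end{itemize}
In this case $F$ is the density of $\nu$.
\end{theorem}

\begin{proof}
If (b) holds, then \eqref{riemann} shows that $Z_n$ converges in law to $F(z)\,\rd z$,
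which is aperiodic.

Assume (a), and set $f_n(x)=\PP(S_n=x)$. We apply Lemma~\ref{le:chain} with $M=\Lambda$,
$\fh=\fg$ and $\eps=\min\{|x|:x\in\Lambda\setminus\{0\}\}$. It shows that every
admissible length function is at most $C\sqrt m$ on $B_m=\Lambda\cap\Omega_m$. By
\eqref{riemann} we have $|B_m|\asymp v_m$. So Proposition~\ref{pr:bounds} applies to a
Cayley graph of $\Lambda$, with $H=\Lambda$ and $p_n(x,y)=f_n(x^{-1}y)$. Together with
\eqref{small} it gives
\[
  v_nf_n\le C,\qquad v_n\sup_x|f_n(gx)-f_n(x)|\to0\quad\text{as } A_ng\to0.
\]
It remains to move $g$ to the right. Since $xg=(\Ad(x)g)x$, the bound \eqref{Adbound}
shows that $v_n|f_n(xg)-f_n(x)|\to0$ uniformly on $\{|z_n|\le R\}$ for every $R$. By
\eqref{scheffe} and tightness, $\|f_n(\,\cdot\,g)-f_n\|_1\to0$ as $A_ng\to0$.
For $m=\lfloor n/2\rfloor$ we have
\[
  \|f_n(\,\cdot\,g)-f_n\|_\infty\le\|f_{n-m}\|_\infty\,\|f_m(\,\cdot\,g)-f_m\|_1,
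\]
and $A_ng\to0$ implies $A_mg\to0$ by Lemma~\ref{le:types}. Hence \eqref{equi} holds, and
Lemma~\ref{le:ident} gives (b).
\end{proof}

Combining the theorem with Theorem~\ref{th:clt} and Proposition~\ref{pr:sums} we obtain
conditions that involve only a single step.

\begin{corollary}\label{co:lattice}
Let $\mu$ be aperiodic on a nilpotent lattice. Then \eqref{llt} holds in each of the
following cases:
\begin{itemize}
\item[(i)] $\mu$ has a finite second moment and an arbitrary mean, and $A_n$, $a_n$ are
as in Theorem~\ref{th:clt};
\item[(ii)] $(A_n)$ is a scaling, $a_n=0$, and $A_n(\xi_1+\dots+\xi_n)$ converges in law
to a measure whose image in $\fg/[\fg,\fg]_\infty$ is aperiodic.
\end{itemize}
\end{corollary}

\begin{remark}
Let $L$ be an operator \eqref{defL} with $c_1>0$ on a Cayley graph of $\Lambda$, and let
$\mu=u(1)$. Then $\mu$ is symmetric and aperiodic. For $n=\lfloor t\rfloor$ the solution
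$u(t)$ is the convolution of $u(n)$ with a member of the tight family
$\{u(r):0\le r\le1\}$. Since $F\in C_0(\fg)$, condition \eqref{W} with $a_n=0$ therefore
implies that
\[
  u_x(t)=|\det A_n|\,\bigl(F(A_nx)+\rmo(1)\bigr),\qquad t\to\infty,
  \;\text{uniformly in } x\in\Lambda .
\]
Formula \eqref{square} has this form, with $\Lambda=\ZZ^2$ and $A_n=n^{-1/\alpha}I$. No
monotonicity or lower bound for the coefficients $c_k$ is involved. For example, every
transformation with $\sum_kk^2c_k\delta_k<\infty$ gives normal diffusion in this
pointwise sense, by Corollary~\ref{co:lattice}\,(i).
\end{remark}

\begin{remark}
Here is a superdiffusive example with directed hops. Let $\fg=\RR^3$ be the Heisenberg
algebra, $[e_1,e_2]=e_3$, and let $\Lambda$ be generated by $e_1$ and $e_2$. Let each step
be $k_1e_1$ or $k_2e_2$ with equal probabilities. Here $k_1$ and $k_2$ are random
non-negative integers that take both values $0$ and $1$ with positive probability, and
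$\PP(k_i>r)\sim r^{-\alpha_i}$ with $0<\alpha_i<1$. Corollary~\ref{co:lattice}\,(ii)
applies with $A_n=\diag(n^{-1/\alpha_1},n^{-1/\alpha_2},n^{-1/\alpha_1-1/\alpha_2})$. In
particular, $\max_x\PP(S_n=x)\sim c\,n^{-2/\alpha_1-2/\alpha_2}$ with $c>0$. This is true
even if the possible hop lengths form a set of density zero.
\end{remark}

\section{Diffusion and superdiffusion on a nilpotent Lie group}
\label{sec:lie}

\noindent
Now let $H=G$. Lemma~\ref{le:chain} then leaves a small remainder, which conjugation
can make large. We overcome this by working in each term of the lower central series
separately. We say that a scaling \emph{preserves the lower central series} if
\begin{equation}\label{lcs}
  A_n\fg_i=\fg_i\quad\text{and}\quad[\fg,\fg_i]_\infty=\fg_{i+1}
  \qquad\text{for all } n \text{ and } i.
\end{equation}
This holds for every scaling by automorphisms and for the dilations associated with the
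filtration $(\fg_i)$. In the next three lemmas $\mu$ is aperiodic on $G$, and \eqref{W}
and \eqref{lcs} hold. We write $\pi(g)f=f(g^{-1}\,\cdot\,)$ for $f\in L^2(G)$.

\begin{lemma}\label{le:layers}
For every $i$ the conclusion of Lemma~\ref{le:chain} holds with $M=\fh=\fg_i$.
\end{lemma}

\begin{proof}
Let $Y_m^{(1)}$ be the variable $Y_m$ from the beginning of Section~\ref{sec:lattice}.
Form the group commutator of independent copies of $Y_m^{(1)}$ and $Y_m^{(i)}$, and
invert it with probability $\frac12$. Let $Y_m^{(i+1)}$ be the product of $\tau$
independent copies of the result. Subadditivity of $\rho$ gives (Y3). By induction the
support of $Y_1^{(i)}$ is the $i$th term of the lower central series of $G$. Likewise,
$A_mY_m^{(i)}$ converges in law to a measure whose support is the $i$th term of the lower
central series of $G_\infty$. Both terms equal $\fg_i$ by \eqref{lcs}.
\end{proof}

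\begin{lemma}\label{le:conc}
The numbers $\sigma_n=\sup_{x,y\in G}\PP(|xS_ny|\le1)$ satisfy $\sigma_n\le C/v_n$.
\end{lemma}

\begin{proof}
Fix a probability density $\phi\in C_c(G)$ that is positive on the closed unit ball, and
choose $R$ with $(\supp\phi)(\supp\phi)^{-1}\subseteq\{|x|<R\}$. Let $\rho$ be admissible
and $m\ge1$. The projection $\fg_i\to\fg_i/\fg_{i+1}$ is a homomorphism onto the additive
group. It does not increase norms and is invariant under conjugation.

Let $A_{m,i}$ be the map induced by $A_m$ on $\fg_i/\fg_{i+1}$. The image of
$\fg_i\cap\Omega_m$ is an ellipsoid whose volume is a fixed multiple of
$|\det A_{m,i}|^{-1}$. So it contains at least $c\,|\det A_{m,i}|^{-1}$ points at mutual
distances at least $R+2$. Lemma~\ref{le:layers} with $\eps=1$ yields a set
$\Sigma_i\subseteq\fg_i$ of the same size on which $\rho\le C\sqrt m$ and whose
projection is $R$-separated. Let $\Sigma=\Sigma_1\cdots\Sigma_\kappa$, where $\fg_\kappa$
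is the last non-zero term.

Consider two products $h=h_1\cdots h_\kappa$ and $\tilde h=\tilde h_1\cdots\tilde h_\kappa$
that first differ in the $i$th factor. Every conjugate of $h^{-1}\tilde h$ lies in
$\fg_i$ and has the same projection as $\tilde h_i-h_i$, so its norm is at least $R$.
Hence $|\Sigma|\ge cv_m$, and for every $y\in G$ the functions $\pi(hy)\phi$,
$h\in\Sigma$, have disjoint supports. Consequently,
\begin{equation}\label{disjoint}
  \biggl\|\frac1{|\Sigma|}\sum_{h\in\Sigma}\pi(hy)\phi\biggr\|_2\le Cv_m^{-1/2}
  \quad\text{for all } y\in G,\qquad \max_\Sigma\rho\le C\sqrt m .
\end{equation}

Now fix $y$ and $n$, and take $\rho$ from Lemma~\ref{le:length} with $f=\pi(y)\phi$. We
compare the vector $(f_k)_{n\le k<2n}$ with the mean of its translates by $\Sigma$. Since
each $f_k$ is a mean of translates of $\phi$, we obtain from \eqref{disjoint} that
\[
  \sqrt n\,\|f_{2n}\|_2\le C\sqrt m\,\|f_n\|_2+C\sqrt n\,v_m^{-1/2}.
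\]
Thus $q_n=\sup_y\|\EE\,\pi(S_ny)\phi\|_2$ satisfies \eqref{rec} with $w_m=v_m^{1/2}$, and
$q_n^2\le C/v_n$.

A compact set is covered by finitely many left translates of the unit ball. Therefore
\begin{equation}\label{cover}
  \sup_{x,y}\EE\,|\psi(xS_ny)|\le C\|\psi\|_\infty\,\sigma_n,\qquad\psi\in C_c(G),
\end{equation}
where $C$ depends only on a compact set that contains $\supp\psi$. The function
$\phi^\sharp(g)=\int\phi(w)\phi(gw)\,\rd w$ is bounded below by a positive constant on the
unit ball, and
\[
  \EE\,\phi^\sharp(xS_{2n}y)=\int\bigl(\EE\,\pi(S_ny)\phi\bigr)(w)\;\EE\,\phi(xS_nw)\,\rd w .
\]
The second factor has integral $1$ and is at most $C\sigma_n$. By the Cauchy--Schwarz
inequality, $\sigma_{2n}\le Cq_n\sigma_n^{1/2}\le\eps\sigma_n+C_\eps/v_n$ for every
$\eps>0$. Since $\sigma_n$ is non-increasing, Lemma~\ref{le:rec} finishes the proof.
\end{proof}

From now on let $\phi\in C_c(G)$ be any probability density, and set
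$f_k=\EE\,\pi(S_k)\phi$. This is the density of $S_k\zeta$, where $\zeta$ is independent
of $S_k$ and has density $\phi$. So its image under $z_k$ converges weakly to $\nu$.
Lemma~\ref{le:conc} and \eqref{cover} give
\begin{equation}\label{micro}
  v_kf_k\le C,\qquad \sup_k\,v_k\|f_k(\,\cdot\,e)-f_k\|_\infty\to0\quad\text{as } e\to0.
\end{equation}

\begin{lemma}\label{le:smooth}
We have $v_n^{1/2}\|f_{2n}(\,\cdot\,g)-f_{2n}\|_2\to0$ as $A_ng\to0$.
\end{lemma}

\begin{proof}
In this proof $n\le k<2n$, so $A_nA_k^{-1}$ and $A_kA_n^{-1}$ are bounded, and all limits
are uniform in $k$. For a family $\mathbf u=(u_k)$ set
$\|\mathbf u\|_n^2=\frac{v_n}n\sum_k\|u_k\|_2^2$. Let $f_k^{i,\delta}(x)$ be the mean of
$f_k(wx)$ over $\{w\in\fg_i:|A_nw|\le\delta\}$. For fixed $\delta$ these are probability
densities that satisfy \eqref{micro}, and their images under $z_k$ are tight by
Lemma~\ref{le:types}. A small translation in $(\fg_i,\cdot_n)$ changes the $\delta$-ball by
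a set of small measure, uniformly in $n$. Since $v_nf_k\le C$, it follows that
\begin{equation}\label{avsmooth}
  v_n\|f_k^{i,\delta}(w\,\cdot\,)-f_k^{i,\delta}\|_\infty\to0
  \qquad\text{as } A_nw\to0,\; w\in\fg_i .
\end{equation}
We show by downward induction on $i$ that
\begin{equation}\label{claim}
  \|\bff(g\,\cdot\,)-\bff\|_n\to0\qquad\text{as } A_ng\to0,\; g\in\fg_i .
\end{equation}
Note that \eqref{claim} implies
\begin{equation}\label{approx}
  \lim_{\delta\to0}\,\limsup_{n\to\infty}\|\bff^{i,\delta}-\bff\|_n=0 .
\end{equation}

The claim is trivial if $\fg_i=\{0\}$. Assume it for $i+1$, and let $g_n\in\fg_i$ with
$A_ng_n\to0$. Let $\rho_n$ be the length function from Lemma~\ref{le:length}. Since
$v_n\|f_n\|_2^2\le C$, we have $\|\bff(h\,\cdot\,)-\bff\|_n\le C\rho_n(h)/\sqrt n$. Use
\eqref{small} and Lemma~\ref{le:layers} with numbers $\eps_n$ that tend to $0$ slowly
enough. This gives $g_n=h_ne_n$ with $\rho_n(h_n)=\rmo(\sqrt n)$, $e_n\in\fg_i$ and
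$e_n\to0$. By the triangle inequality it suffices to treat $e_n$.

We have $e_nx=wxe_n$ with $w=e_n\Ad(x)(e_n^{-1})\in\fg_{i+1}$. By \eqref{Adbound},
$A_nw\to0$ uniformly for $|z_k(x)|\le R$. For $u_k=f_k^{i+1,\delta}$ the relations
\eqref{micro} and \eqref{avsmooth} therefore show that $v_n|u_k(e_nx)-u_k(x)|\to0$
uniformly on this set. By \eqref{scheffe} and tightness,
\[
  v_n\|u_k(e_n\,\cdot\,)-u_k\|_2^2\le C\|u_k(e_n\,\cdot\,)-u_k\|_1\to0 .
\]
Together with \eqref{approx} for $i+1$ this proves \eqref{claim}.

Finally, take $u_k=f_k^{1,\delta}$ and use $xg=(\Ad(x)g)x$. In the same way
\eqref{Adbound}, \eqref{avsmooth}, \eqref{scheffe} and \eqref{approx} give
$\|\bff(\,\cdot\,g)-\bff\|_n\to0$ as $A_ng\to0$. Right translations commute with $\pi$, so
$\|f_k(\,\cdot\,g)-f_k\|_2$ is non-increasing in $k$. The assertion follows.
\end{proof}

This brings us to Stone's theorem. The measure $\mu$ need not have a density; it may,
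for instance, be finitely supported.

\begin{theorem}\label{th:stone}
Let $\mu$ be an aperiodic probability measure on a simply connected nilpotent Lie group
$G$. Suppose that \eqref{W} holds for a scaling that preserves the lower central series.
Then $\nu$ has a density $F\in C_0(\fg)$, and for every $\phi\in C_c(G)$,
\begin{equation}\label{stone}
  \EE\,\phi(x^{-1}S_n)
  =|\det A_n|\,\biggl(F\bigl(A_n(a_n^{-1}x)\bigr)\int_G\phi+\rmo(1)\biggr),
  \qquad n\to\infty,
\end{equation}
uniformly in $x\in G$.
\end{theorem}

\begin{proof}
By linearity we may assume that $\phi$ is a probability density. After replacing $\phi$
by $y\mapsto\phi(y^{-1})$, the left-hand side is $f_n(x)$. By Lemma~\ref{le:ident} it
suffices to verify \eqref{equi}.

Let $N$ be large and $n=\lfloor N/3\rfloor$, and let $\hat f_k(x)$ be the mean of
$f_k(xg)$ over $\{g:|A_ng|\le\delta\}$. For fixed $\delta$ the functions $\hat f_N$ satisfy
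\eqref{equi}, by the argument for \eqref{avsmooth}. So it is enough to show that
\begin{equation}\label{last}
  \lim_{\delta\to0}\,\limsup_{N\to\infty}v_N\|\hat f_N-f_N\|_\infty=0 .
\end{equation}
Let $\chi\in C_c(G)$ be a probability density. Since
$\hat f_N-f_N=\EE\,\pi(S_{N-2n})(\hat f_{2n}-f_{2n})$, we have
\[
  \int(\hat f_N-f_N)(xw)\,\chi(w)\,\rd w
  =\int(\hat f_{2n}-f_{2n})(y)\;\EE\,\chi\bigl(x^{-1}S_{N-2n}y\bigr)\,\rd y .
\]
The last factor has integral $1$ and is at most $C_\chi/v_n$, by Lemma~\ref{le:conc} and
\eqref{cover}. By the Cauchy--Schwarz inequality and Lemma~\ref{le:smooth}, the
right-hand side multiplied by $v_N$ tends to $0$ uniformly in $x$, as first $N\to\infty$
and then $\delta\to0$.

On the left-hand side, $\hat f_N(xw)$ may be replaced by $\hat f_N(x)$ with an error
$\rmo(1/v_N)$, because $A_Nw\to0$ uniformly on $\supp\chi$. By \eqref{micro}, replacing
$f_N(xw)$ by $f_N(x)$ costs at most $\eps/v_N$ if $\supp\chi$ is close enough to $0$.
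As $\eps>0$ is arbitrary, \eqref{last} follows.
\end{proof}

If the mean $\bar x$ vanishes, the filtration in Theorem~\ref{th:clt} is the lower central
series. This gives the following result, in which the order of the moment cannot be
lowered even for $G=\RR$.

\begin{corollary}
Let $\mu$ be an aperiodic probability measure on $G$ with a finite second moment whose
image in $\fg/\fg_2$ has mean zero. Then \eqref{stone} holds with $a_n=0$ and
$A_n=\Delta_{n^{-1/2}}$. Here $|\det A_n|=n^{-Q/2}$ with $Q=\sum_i\dim\fg_i$.
\end{corollary}

\begin{remark}\label{re:counter}
In contrast to the lattice case, Theorem~\ref{th:stone} is false without \eqref{lcs}.
Let $G$ be the Heisenberg group with $[e_1,e_2]=e_3$. Fix a large integer $p$, and set
$n_1=2$ and $n_{j+1}=n_j^{p+8}$. Let $\mu$ be the symmetric probability measure that is
proportional to the sum of the following point masses:
\begin{alignat*}{2}
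  &1 &\quad&\text{at } 0,\ \pm e_1,\ \pm\sqrt2\,e_2,\\
  &k^{-6/5} &&\text{at } \pm ke_2,\quad k\ge1,\\
  &n_j^{-1/4} &&\text{at } \pm n_je_2,\quad j\ge1,\\
  &k^{-1-1/p} &&\text{at } \pm(k/n_{j+1},0,k),\quad n_j<k\le n_{j+1},\; j\ge1.
\end{alignat*}
It is aperiodic by Lemma~\ref{le:aper}. The maps $A_n=\diag(n^{-1/2},n^{-5},n^{-p})$ form
a scaling with a commutative limit. The rescaled sums converge to a product of three
non-degenerate stable laws, so \eqref{W} holds by Proposition~\ref{pr:sums}.

Let $n=n_j$ and $T=n_{j+1}$, and consider $n$ consecutive steps. With probability at least
$c>0$, their second coordinates are all at most $n^5$ and their third coordinates at most
$n^p$ in modulus. Condition on this event. Let $S$ be the product of the steps, and let
$S^\circ$ be the product after each step whose third coordinate exceeds $n$ in modulus has
been replaced by $0$. The factors of $S^\circ$ are independent, identically distributed
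and symmetric. The product of the first $n/2$ of them has coordinates of the form
$(k+k'\sqrt2)/(2n)$ with integers $|k|,|k'|\le4n^8$. Hence it takes at most $n^C$ values,
with $C$ independent of $p$. By symmetry and the Cauchy--Schwarz inequality, $S^\circ=0$
with probability at least $n^{-C}$.

If $S^\circ=0$, then $S=(\sigma/T,0,\sigma+\vartheta)$, where $\sigma$ is the sum of the
third coordinates of the replaced steps, $|\sigma|\le n^{p+1}$ and
$|\vartheta|\le n^{p+1}T^{-1}n^6=1/n$. So $(Te_2)S(-Te_2)=(\sigma/T,0,\vartheta)$ lies in
the unit ball. The two outer steps have joint probability at least $cT^{-1/2}$. Therefore
\[
  v_{n+2}\,\PP\bigl(|S_{n+2}|\le1\bigr)\ge c\,n^{p-C-(p+8)/2},
\]
which tends to infinity along $(n_j)$ if $p>2C+8$. Thus \eqref{stone} fails, even at $x=0$.
\end{remark}

\end{document}
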